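\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tE}{\widetilde{\mathbf{E}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\ii}{\mathrm{i}}

\title{\large\bf JOINT MOMENTS WITH REAL EXPONENTS FOR HYPERELLIPTIC $L$-FUNCTIONS, UNIFORMLY IN THE GENUS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Keating and Snaith predicted the moments of $L$-functions for all real exponents, and Hughes did the same for the joint moments of Hardy's function and its derivative. The random matrix limits in these predictions are now theorems. Over function fields, the arithmetic statements for general real exponents follow from equidistribution when the size $q$ of the field tends to infinity before the genus $g$. We prove them, unconditionally, for quadratic $L$-functions over $\mathbb F_q[t]$ when $q$ and $g$ tend to infinity in any manner, in particular when $g\to\infty$ first. We obtain every positive moment of the central value, the joint moments for all $s>0$ and $-\frac12<h<s+\frac12$, and every positive moment of the derivative at the zeros. These follow from a comparison with Haar measure which is uniform in the genus and applies to any continuous homogeneous local functional of the $L$-function.
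\end{abstract}

\section{Introduction}

Let $q$ be a power of an odd prime, let $g\ge1$ and put $N=2g$. Denote by $\E_q$ the average over monic squarefree $D\in\mathbb F_q[t]$ of degree $2g+1$. With $\chi_D=(D/\cdot)$, and $P$ running over monic irreducible polynomials, introduce
\begin{equation}\label{LDef}
\Lambda_D(x)=\prod_P\Big(1-\chi_D(P)(x/\sqrt q)^{\deg P}\Big)^{-1},\qquad Z_D(\theta)=e^{-\ii g\theta}\Lambda_D(e^{\ii\theta}).
\end{equation}
By Weil's theorem, $\Lambda_D(x)=\det(1-x\Theta_D)$ for a conjugacy class $\Theta_D$ of $\mathrm{USp}(N)$. Thus $L(\frac12,\chi_D)=\Lambda_D(1)\ge0$. The function $Z_D$ is real on $\mathbb R$, and is the Hardy function of the curve $y^2=D(t)$.

Keating and Snaith \cite{KS1,KS2} conjectured that the moments of $L$-functions, for real exponents, are governed by those of characteristic polynomials of random matrices. Hughes \cite{Hughes} extended this to the means of $|Z|^{2s-2h}|Z'|^{2h}$, where $Z$ is Hardy's function. The existence of his random matrix limit for real exponents was proved by Assiotis, Keating and Warren \cite{AKW}. Assiotis, Gunes and Soor \cite{AGS} treated all circular Jacobi $\beta$-ensembles, and expressed the limits through random variables $\mathsf X_\beta(\tau)$. See \cite{AGKW,BW} for higher derivatives and further ranges of the parameters.

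Much less is known about the arithmetic conjectures behind this work. For the Riemann zeta function, no asymptotic formula on the critical line is known for non-integer $s$, although there are sharp bounds \cite{Harper,CH}. Over function fields, Deligne's equidistribution theorem \cite{KatzSarnak} reduces such questions to random matrices if $q\to\infty$ with $g$ fixed. The limit which corresponds to the number field problem is $g\to\infty$. In that limit, Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPR} evaluated every \emph{integer} moment of $L(\frac12,\chi_D)$, for $q$ large in terms of the exponent; see \cite{Florea} for earlier work. Wang \cite{Wang} extended their method to ratios whose denominators stay at a fixed distance from the critical line, and to the one-level density. To our knowledge, no non-integer moment has been evaluated with $g$ allowed to grow independently of $q$.

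In this paper we do so. Let $G$ be the Barnes function. Recall from \cite[Proposition 3.7 and Lemma 3.10]{AGS} that if Haar measure on $\mathrm U(N)$, with eigenangles $\theta_j$, is tilted by $|\det(1-\Theta)|^{2s}$, then $N^{-1}\sum_j\cot(\theta_j/2)$ converges in law to a symmetric random variable $\mathsf X_2(s)$. Our main result is the following.

\begin{thm}\label{Main}
Let $k,s>0$ and $-\frac12<h<s+\frac12$ be real. Let $I\subset(0,\pi)$ be a compact interval of positive length, and put $c_I(s)=\int_I(2\sin\theta)^{-s^2-s}d\theta$. Then, as $\min(q,g)\to\infty$,
\begin{align}
\E_q\big[L(\tfrac12,\chi_D)^k\big]&\sim 2^{k^2/2}\frac{G(1+k)\sqrt{\Gamma(1+k)}}{\sqrt{G(1+2k)\Gamma(1+2k)}}\;g^{k(k+1)/2},\label{Central}\\
\E_q\int_I|Z_D|^{2s-2h}|Z_D'|^{2h}\,d\theta&\sim c_I(s)\frac{G(1+s)^2}{G(1+2s)}\,2^{-2h}\,\mathbb E\big[|\mathsf X_2(s)|^{2h}\big]\,N^{s^2+2h},\label{Joint}\\
\E_q\sum_{\theta\in I:\,Z_D(\theta)=0}|Z_D'(\theta)|^{2s}&\sim\frac{c_I(s)}{2\pi}\frac{G(2+s)^2}{G(3+2s)}\,N^{(s+1)^2}.\label{Discrete}
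\end{align}
All three constants are finite and positive.
\end{thm}

These are the predictions of Keating--Snaith, of Hughes, and of Hughes--Keating--O'Connell \cite{HKO}, respectively. They follow from a more general statement.

For $R\ge4$, let $\mathcal B_R$ be the space of functions continuous on $|z|\le R$ and holomorphic inside, with the supremum norm $\|\cdot\|$. Call $\Phi:\mathcal B_R\to\mathbb C$ \emph{admissible} if it is continuous and $\Phi(cF)=|c|^{2s}\Phi(F)$ for all $c\in\mathbb C$. This implies $|\Phi(F)|\ll\|F\|^{2s}$. For an $N\times N$ unitary matrix $\Theta$ and $\theta\in[0,\pi]$, set
\[
f(z)=\det\big(1-e^{\ii\theta-z/N}\Theta\big),\qquad \omega=\min(N,1/\sin\theta),\qquad \cN=N^{s^2}\omega^{s^2+s}.
\]
We write $\E_\Sp$ and $\E_\U$ for the Haar averages on $\mathrm{USp}(N)$ and $\mathrm U(N)$. Under $\E_q$ we take $\Theta=\Theta_D$. Under $\E_\U$ the law of $f$ does not depend on $\theta$.

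\begin{thm}\label{Compare}
Let $s>0$ and let $\Phi$ be admissible. Then
\begin{equation}\label{CompareA}
\lim_{q\to\infty}\ \sup_{g\ge1}\ \sup_{\theta\in[0,\pi]}\ \frac{|\E_q\Phi(f)-\E_\Sp\Phi(f)|}{\cN}=0 .
\end{equation}
Moreover, as $g\to\infty$, uniformly for $\theta$ in compact subsets of $(0,\pi)$,
\begin{equation}\label{CompareB}
(2\sin\theta)^{s^2+s}\,\E_\Sp\Phi(f)=\E_\U\Phi(f)+o(N^{s^2}).
\end{equation}
\end{thm}

\begin{rmk}
For each $\varepsilon>0$ and every \emph{fixed} sufficiently large $q$, the upper and lower limits as $g\to\infty$ of the ratio of the two sides of (\ref{Central}), (\ref{Joint}) or (\ref{Discrete}) lie within $\varepsilon$ of $1$. This is the order of limits in which Ellenberg, Venkatesh and Westerland \cite{EVW} proved a Cohen--Lenstra law. We do not prove that the limit exists for fixed $q$. The conjectures for fixed $q$ contain an Euler product which tends to $1$ as $q\to\infty$, and our error term is too weak to detect it.
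\end{rmk}

\begin{rmk}
The range of $h$ is optimal, since outside it the integrand in (\ref{Joint}) is not integrable at a simple zero of $Z_D$ or at a zero of $Z_D'$ between two zeros. Also, $\prod_j|(\frac{d}{dz}+\frac12)^{n_j}F(0)|^{2h_j}$ is admissible if $h_j>0$ and $\sum_jh_j=s$. So Theorem \ref{Compare} transfers the formulae of \cite{AGKW} for higher derivatives to $Z_D(\theta)$ at each $\theta\in(0,\pi)$.
\end{rmk}

We now describe the proof. The moments come from a polynomially small proportion of the curves, so convergence of the local statistics of the zeros would not be enough. The topological input bounds the average of a character of $\mathrm{USp}(N)$ by $q^{-cg}C^g$ times its dimension. It is therefore useful only for test functions whose characters have total dimension $e^{O(g)}$, and $|f|^{2s}$ is not such a function.

In Section \ref{SecWeight} we replace $|f|^{2s}$ by a polynomial weight times a bounded local functional. The weight is a product of truncated exponentials, as in Harper \cite{Harper} and Radziwi\l\l--Soundararajan \cite{RS}. The separation of primes from local zeros is in the spirit of \cite{GHK}. In Section \ref{SecCompare} we show that the weight, multiplied by any fixed polynomial in local linear statistics, has total dimension $e^{O(g)}$. On such functions $\E_q$ acts as Haar measure with a polynomial density, which is a truncated version of the density in Sawin's model \cite{Sawin}. A twisted ratios formula shows that this density has relative effect $O(q^{-1/2})$, and the method of moments completes the comparison. Theorem \ref{Main} is deduced in Section \ref{SecMain}.

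\section{Preliminaries}

We fix $s$, $R$ and $\Phi$. The constants $C,c>0$ and all implied constants may depend on these, but not on $q,g,\theta$.

For a partition $\lambda$ with at most $g$ parts, let $V_\lambda$ be the corresponding irreducible representation of $\mathrm{USp}(N)$, and let $\mathsf{sp}_\lambda$ be its character. Our main external input is the following.

\begin{thm}[\cite{BDPW,MPPR}]\label{Top}
There are absolute constants $c_0,C_0,g_0>0$ such that, for all odd $q$, all $g\ge g_0$ and all $\lambda$ with $|\lambda|>g/2$,
\[
|\E_q\,\mathsf{sp}_\lambda|\le C_0^g\,q^{-c_0g}\dim V_\lambda .
\]
\end{thm}

This is assembled from those papers as follows; see also \cite{Wang}. The trace formula and Deligne's bounds give $|\E_q\mathsf{sp}_\lambda|\le2\sum_jq^{-j/2}\dim H_j$, where $H_j$ is the homology of the braid group on $2g+1$ strands with coefficients in $V_\lambda$. The total dimension is at most $C^g\dim V_\lambda$ \cite[Lemma 11.3.13]{BDPW}. For $j\le cg$, uniformly in $\lambda$, the group $H_j$ equals the stable homology \cite[Theorem 1.4]{MPPR}. The stable homology vanishes for $j<|\lambda|/4$ \cite[Theorem 7.0.2]{BDPW}.

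Put $p_m=\operatorname{Tr}\Theta^m$. A \emph{polynomial} will mean a polynomial in the $p_m$, and also in the $\bar p_m$ in the case of $\mathrm U(N)$, where $\deg p_m=\deg\bar p_m=m$. We write $|Q|_1$ for the sum of the absolute values of the coefficients of $Q$, and $|P|=q^{\deg P}$. By (\ref{LDef}),
\begin{equation}\label{Explicit}
p_m(\Theta_D)=-q^{-m/2}\sum_{d\mid m}d\sum_{\deg P=d}\chi_D(P)^{m/d}.
\end{equation}
Each of the three averages has an idealised version.
\begin{itemize}
\item Under $\tE_q$, replace the $\chi_D(P)$ in (\ref{Explicit}) by independent symmetric variables $X_P\in\{0,\pm1\}$, with $\mathbb P(X_P=0)=1/(|P|+1)$.
\item Under $\tE_\Sp$, the $p_m$ are independent real Gaussians with mean $-\mathbf 1_{2\mid m}$ and variance $m$.
\item Under $\tE_\U$, the $p_m$ are independent rotation invariant complex Gaussians with $\tE_\U|p_m|^2=m$.
\end{itemize}
For a finitely supported complex sequence $t$, put $\mathsf e_t=\exp(-\sum_mt_mp_m/m)$. For every polynomial $Q$,
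\begin{equation}\label{Shift}
\tE_\Sp[\mathsf e_tQ(p)]=\cG(t)\,\tE_\Sp[Q(p-t)],\qquad \cG(t):=\exp\sum_{m\ge1}\frac{t_m^2+t_{2m}}{2m}.
\end{equation}

\begin{lem}\label{Short}
If $\deg Q\le e$, then $|\E_qQ-\tE_qQ|\ll(3\sqrt q)^e\,q^{-g}\,|Q|_1$.
\end{lem}

\begin{proof}
The argument is standard. For monic $F$ put $\psi=(\cdot/F)$. The series $\sum_D\psi(D)u^{\deg D}$, over monic squarefree $D$, equals
\[
L(u,\psi)(1-qu^2)\prod_{P\mid F}(1-u^{2\deg P})^{-1}.
\]
If $F$ is not a square, $L(u,\psi)$ is a polynomial of degree less than $\deg F$, with inverse roots of modulus at most $\sqrt q$. If $F$ is a square, $L(u,\psi)=(1-qu)^{-1}\prod_{P\mid F}(1-u^{\deg P})$. In both cases the series is $O(3^{\deg F})$ on $|u|=q^{-1/2}$. Cauchy's formula, with the residue at $1/q$ in the second case, gives
\[
\E_q\chi_D(F)=\tE_q\prod_{P^a\|F}X_P^a+O(3^{\deg F}q^{-g}).
\]
The coefficients in (\ref{Explicit}) have absolute sum $q^{m/2}$, and the lemma follows.
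\end{proof}

\begin{lem}\label{Euler}
(a) If $t$ is real and $|t_m|\le\rho$, then $\tE_q\mathsf e_t\le\cG(t)e^{C(\rho+\rho^2)}$.

(b) If $t$ is complex, $|t_m|\le\rho2^m$ and $q\ge q_0(\rho)$, then $\tE_q\mathsf e_t=\cG(t)(1+O_\rho(q^{-1/2}))$.
\end{lem}

\begin{proof}
The expectation factors over $P$. For $\deg P=d$, the factor is
\[
\tE_q\exp\sum_{j\ge1}t_{jd}X_P^j|P|^{-j/2}/j .
\]
The number of such $P$ is at most $q^d/d$, and equals $q^d/d+O(q^{d/2})$.

For (a), the terms with $j\ge3$ are $O(\rho|P|^{-3/2})$. Average over the sign of $X_P$ using $\cosh y\le e^{y^2/2}$, and over $X_P^2$ using Hoeffding's lemma. The logarithm of the factor is then at most $(t_d^2+t_{2d})/(2|P|)+O((\rho+\rho^2)|P|^{-3/2})$. Now sum over $P$.

For (b), Taylor expansion shows that the logarithm of the factor equals $(t_d^2+t_{2d})/(2|P|)+O_\rho((2/\sqrt q)^{3d})$. Again sum over $P$.
\end{proof}

Our last ingredient is a twisted ratios formula. Put $f_+=f$ and $f_-(z)=\overline{f(\bar z)}$. We consider products
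\begin{equation}\label{PiDef}
\Pi=\prod_{j=1}^r\frac{f_{\sigma_j}(\alpha_j)}{f_{\sigma_j}(\gamma_j)},\qquad \sigma_j\in\{\pm1\},\quad\Re\alpha_j=j,\quad1\le\Re\gamma_j\le3 .
\end{equation}
Let $x_j=e^{\ii\sigma_j\theta-\alpha_j/N}$ and $y_j=e^{\ii\sigma_j\theta-\gamma_j/N}$. For $\epsilon\in\{\pm1\}^r$ let $x_j'=x_j^{\epsilon_j}$. We say that $x'_j$ lies on \emph{side} $\epsilon_j\sigma_j$, and that $y_j$ lies on side $\sigma_j$. Put
\[
\tau^\pm_m=\sum_{\epsilon_j\sigma_j=\pm1}(x_j')^m-\sum_{\sigma_j=\pm1}y_j^m,\qquad\tau=\tau^++\tau^-,\qquad\kappa=\tau_0^+=-\tau_0^-,
\]
\[
b_\epsilon=\prod_{\epsilon_j=-1}x_j^N\cdot\frac{\prod_{j,l}(1-x_j'y_l)}{\prod_{j\le l}(1-x_j'x_l')\prod_{j<l}(1-y_jy_l)} .
\]
Define $b^\U_\epsilon$ in the same way, keeping in the fraction only the factors which pair opposite sides.

\begin{lem}\label{Twisted}
If $\deg Q<N-r$, then
\[
\E_\Sp[Q\Pi]=\sum_\epsilon b_\epsilon\,\tE_\Sp[Q(p-\tau)],\qquad
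\E_\U[Q\Pi]=\sum_{\epsilon:\,\kappa=0}b^\U_\epsilon\,\tE_\U[Q(p-\tau^-,\bar p-\tau^+)].
\]
In particular $\E_\Sp=\tE_\Sp$ and $\E_\U=\tE_\U$ on polynomials of degree less than $N$.
\end{lem}

\begin{proof}
For $Q=1$ these are the ratios theorems \cite[Theorems 4.1 and 4.2]{CFZ}. They remain valid, with the same formulae, when further numerator variables are added. We use this to extract a twist, as is done for $\zeta$ in \cite{WX}.

Let $e=\deg Q$. In the symplectic case, add the numerator variables $\delta v_1,\dots,\delta v_e$, where $v$ is generic and $\delta\to0$. This multiplies $\Pi$ by $\mathsf e_t$, with $t_m=\sum_j(\delta v_j)^m$. Each new variable that is inverted contributes a factor $O(\delta^N)$, together with $r$ factors $1-y_l/(\delta v_j)=O(1/\delta)$. All other factors stay bounded. The terms in which no new variable is inverted add up to
\[
\sum_\epsilon b_\epsilon\,\cG(t)\exp\Big(\sum_mt_m\tau_m/m\Big)=\sum_\epsilon b_\epsilon\,\tE_\Sp[\mathsf e_t(p-\tau)].
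\]
So this expression agrees with $\E_\Sp[\mathsf e_t\Pi]$ up to degree $e$ in $\delta$. The power sums $t_1,\dots,t_e$ of $e$ variables are algebraically independent. Comparing their coefficients proves the formula for every monomial in $p$ of degree at most $e$.

In the unitary case, add $e$ variables to each of $\det(1-x\Theta)$ and $\det(1-x\Theta^*)$. Inverted new variables again contribute $O(\delta^{N-r})$. If $t$ and $t'$ are the two families of power sums, the remaining terms are $b^\U_\epsilon\exp\sum_m(t_mt_m'+t_m\tau_m^-+t'_m\tau^+_m)/m$. We conclude in the same way.
\end{proof}

\section{Reduction to a polynomial weight}\label{SecWeight}

In this section $\E$ is any one of $\E_q$ (with $q\ge11$), $\E_\Sp$ and $\E_\U$, and $\tE$ is its idealised version. In the unitary case $\cN$ stands for $N^{s^2}$. Constants do not depend on the scales $A$ and $B$.

\subsection{Linear statistics}

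Let $A\ge1$, and let $k$ be a smooth function on $[0,\infty)$ which decays exponentially with its derivatives. Put
\[
\ell_A[k]=\frac AN\sum_{m\ge1}k\Big(\frac{mA}N\Big)p_me^{\ii m\theta},\qquad \sC_A=\sum_{x:\,f(\ii x)=0}\frac1{1+x^2/A^2}.
\]
The zeros of $f$ are purely imaginary, and are counted with multiplicity. Let $\|k\|_*=\|k\|_{L^1}+2\|k''\|_{L^1}$. If $k(0)=0$, Poisson summation gives $\ell_A[k]=\sum_x\hat k(x/A)$, where $\hat k(\xi)=\int_0^\infty k(u)e^{\ii u\xi}du$ satisfies $(1+\xi^2)|\hat k(\xi)|\le\|k\|_*$. Applying Poisson summation also to $e^{-|u|}$, we obtain
\begin{equation}\label{Poisson}
|\ell_A[k]|\le\|k\|_*\,\sC_A\quad\text{if }k(0)=0,\qquad\qquad \sC_A=\tfrac A2+\Re\ell_A[e^{-u}].
\end{equation}
Fix a smooth nonincreasing function $\varphi$, supported in some $[0,M]$, with $\varphi(0)=1$ and $\|\varphi-e^{-u}\|_*\le\frac12$. Define
\[
\mathsf P_A=-\sum_{m\ge1}\varphi\Big(\frac{mA}N\Big)\frac{p_me^{\ii m\theta}}m,\qquad \mathsf D_A=\Re(\mathsf P_A-\mathsf P_{2A}),\qquad \mathsf V_A=\ell_A[\varphi],\qquad F_A=fe^{-\mathsf P_A}.
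\]
The polynomials $\mathsf P_A,\mathsf D_A,\mathsf V_A$ have degree at most $MN/A$, and vanish for $A>MN$.

\begin{lem}\label{Pointwise}
For every $\Theta$ and every $A\ge1$,
\[
\tfrac13(A-2|\mathsf V_A|)\le\sC_A\le A+2|\mathsf V_A|,\qquad \sup_{|z|\le A}|F_A(z)|\le e^{C(A+|\mathsf V_A|)} .
\]
\end{lem}

\begin{proof}
By (\ref{Poisson}), $|\sC_A-\frac A2-\Re\mathsf V_A|\le\frac12\sC_A$. This gives the first claim.

For $|v|\le A$ we have $\log F_A(A+\ii v)=\ell_A[k]$, with $k(u)=(\varphi(u)-e^{-(1+\ii v/A)u})/u$. Both $k(0)$ and $\|k-k(0)\varphi\|_*$ are bounded, so $\ell_A[k]\ll|\mathsf V_A|+\sC_A$. Next, $|1-e^{\ii a-x/N}|^2=2e^{-x/N}(\cosh(x/N)-\cos a)$. Hence $e^{x/2}|f(x+\ii v)|$ is an increasing function of $|x|$. Therefore $|f(x+\ii v)|\le e^A|f(A+\ii v)|$ for $|x|\le A$, and the second claim follows.
\end{proof}

\subsection{The weight}

From now on $A$ and $B$ are powers of $2$ which exceed a sufficiently large constant $A_*\ge\max(8M,R+1)$. Let $E_K(w)=\sum_{j\le K}w^j/j!$ and $K_B=\lceil B^{4/5}\rceil$. Define
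\[
W_A=\prod_{B\ge A}E_{K_B}(s\mathsf D_B)^2,\qquad \Omega_A=\big\{|\mathsf D_B|,\,|\Re\mathsf V_B|,\,|\Im\mathsf V_B|\le B^{3/4}\text{ for all }B\ge A\big\}.
\]
Thus $W_A$ is a nonnegative polynomial. Each of $\mathsf D_B$, $\Re\mathsf V_B$ and $\Im\mathsf V_B$ has the form
\begin{equation}\label{Unit}
\Re\sum_m\frac{t_mp_m}m,\qquad |t_m|\ll\frac{mB}N\,\mathbf 1_{m\le MN/B}.
\end{equation}
Since $\sum_{B\ge A}K_B/B\ll A^{-1/5}$, we have $\deg W_A\le g/2$. Since $|\mathsf D_B|_1\ll1$, we have $|W_A|_1\le N^C$. If $|w|\le sB^{3/4}$, then $E_{K_B}(w)=e^w(1+O(e^{-K_B}))$. Consequently,
\begin{equation}\label{OnGood}
W_A=e^{2s\Re\mathsf P_A}(1+O(1/A))\quad\text{and}\quad\|F_A\|\le e^{C_1A}\qquad\text{on }\Omega_A,
\end{equation}
for some constant $C_1$.

We shall write $W_A$ as a mixture of exponentials. By Cauchy's formula,
\[
E_K(w)=e^w-\frac1{2\pi\ii}\oint_{|z|=2}\frac{e^{zw}\,dz}{z^{K+1}(z-1)} .
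\]
This is the integral of $e^{zw}$ against the sum of $\delta_1$ and a measure of total variation at most $2^{-K}$. Multiplying these representations gives a complex measure $\mu$ on sequences $(\xi_B)_{B\ge A}$, with $|\xi_B|\le6s$, such that
\begin{gather}
W_A=\int\exp\Big(-\sum_m\frac{u_m}m\Re(p_me^{\ii m\theta})\Big)d\mu,\label{Mixture}\\
u_m=2s\varphi\Big(\frac{mA}N\Big)+w_m,\qquad w_m=\sum_{B\ge A}\xi_B\Big(\varphi\Big(\frac{mB}N\Big)-\varphi\Big(\frac{2mB}N\Big)\Big).\nonumber
\end{gather}
The measure $\mu$ does not depend on $N$ or $\theta$. Let $n$ be the number of nonzero $\xi_B$. For every fixed $C$,
\begin{equation}\label{MixtureBounds}
|w_m|\le6s,\qquad\sum_m\frac{|w_m|}m\ll n,\qquad\int e^{Cn}d|\mu|\le\prod_B(1+e^C2^{-K_B})^2\ll1 .
\end{equation}

The sequence $t^0_m=2s\varphi(mA/N)\cos m\theta$ satisfies
\begin{equation}\label{Size}
\cG(t^0)\ll N^{s^2}\omega^{s^2+s}.
\end{equation}
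Indeed, with $a=A/N$,
\[
\log\cG(t^0)=s^2\sum_m\frac{\varphi(ma)^2}m+\sum_m\big(s^2\varphi(ma)^2+s\varphi(2ma)\big)\frac{\cos2m\theta}m .
\]
The partial sums of $\sum\cos(2m\theta)/m$ with $m\le N$ are at most $\log\omega+O(1)$. Since $\varphi$ is monotone, (\ref{Size}) follows by partial summation.

Fix a continuous $\psi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\Phi_A(F)=\Phi(F)\psi(e^{-C_1A}\|F\|)$. This functional is continuous, and is bounded by $e^{CA}$.

\begin{prop}\label{Reduction}
We have
\begin{gather}
\E\|f\|^{2s}\ll\cN,\qquad \E\big[\|f\|^{2s};\Omega_A^c\big]\ll e^{-A}\cN,\label{Tail}\\
\E\Phi(f)=\E[W_A\Phi_A(F_A)]+O(\cN/A).\label{Reduce}
\end{gather}
\end{prop}

\begin{proof}
For every finitely supported complex $t$,
\begin{equation}\label{Laplace}
\tE\exp\Big(2s\Re\mathsf P_A+\Re\sum_m\frac{t_mp_m}m\Big)\ll\cN\exp\Big(C\sum_m\frac{|t_m|+|t_m|^2}m+C\sup_m|t_m|^2\Big).
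\end{equation}
For $\tE_\Sp$ this follows from (\ref{Shift}) and (\ref{Size}). For $\tE_q$ use also Lemma \ref{Euler}(a). For $\tE_\U$ the left side equals $\exp\sum_m|2s\varphi(mA/N)e^{\ii m\theta}-t_m|^2/(4m)$.

Let $Y$ be one of $\mathsf D_B,\Re\mathsf V_B,\Im\mathsf V_B$, and let $r=\lfloor B/(8M)\rfloor$. We have
\[
Y^{2r}\le(2r)!\,r^{-r}\big(e^{\sqrt rY}+e^{-\sqrt rY}\big).
\]
Take absolute values inside (\ref{Mixture}) and apply (\ref{Laplace}). By (\ref{Unit}) and (\ref{MixtureBounds}), the exponent on the right of (\ref{Laplace}) is $O(n+r)$. Hence $\tE[W_AY^{2r}]\ll(Cr)^r\cN$.

The polynomial $W_AY^{2r}$ has degree at most $g$, and $|W_AY^{2r}|_1\le N^CC^r$. By Lemmas \ref{Short} and \ref{Twisted}, the same bound therefore holds with $\E$ in place of $\tE$. In the same way, $\E W_A\ll\cN$. Markov's inequality now gives, for all $A$ and $B$,
\begin{equation}\label{Markov}
\E\big[W_A;|Y|>B^{3/4}\big]\ll(CrB^{-3/2})^r\cN\ll e^{-cB\log B}\cN .
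\end{equation}

The event $\Omega_A^c$ is the union of the events $\Omega_{2B}\setminus\Omega_B$ with $B\ge A$. On $\Omega_{2B}$ we have $\|f\|^{2s}\ll e^{CB}W_{2B}$, by (\ref{OnGood}). Thus
\[
\E\big[\|f\|^{2s};\Omega_A^c\big]\ll\sum_{B\ge A}e^{CB-cB\log B}\,\cN\ll e^{-A}\cN .
\]
For one fixed value of $A$ we also have $\E[\|f\|^{2s};\Omega_A]\ll\E W_A\ll\cN$. This proves (\ref{Tail}).

On $\Omega_A$, homogeneity and (\ref{OnGood}) give $W_A\Phi_A(F_A)=\Phi(f)(1+O(1/A))$. The contribution of $\Omega_A^c$ to $\E\Phi(f)$ is bounded by (\ref{Tail}). Its contribution to $\E[W_A\Phi_A(F_A)]$ is $\ll e^{CA}\sum_{B\ge A}e^{-cB\log B}\cN\ll\cN/A$, by (\ref{Markov}). This proves (\ref{Reduce}).
\end{proof}

\section{Proof of Theorem \ref{Compare}}\label{SecCompare}

We now fix $A$ and write $W=W_A$. Constants may depend on $A$, on the number $r$ of factors in (\ref{PiDef}), and on the test functions $k$. We take $q$ and $g$ sufficiently large in terms of these.

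\subsection{A polynomial density for the arithmetic measure}

For a finite sum $H=\sum_\lambda h_\lambda\mathsf{sp}_\lambda$, put $\|H\|_{\dim}=\sum_\lambda|h_\lambda|\dim V_\lambda$. This norm is submultiplicative, because tensor product multiplicities are nonnegative and dimensions multiply. Let $d=\lfloor g/2\rfloor$ and define
\[
\Xi=\sum_{|\lambda|\le d}(\E_q\mathsf{sp}_\lambda)\,\mathsf{sp}_\lambda .
\]
The characters with $|\lambda|\le d$ span the same functions as the polynomials of degree at most $d$. So we regard $\Xi$ as such a polynomial. By orthogonality, $\E_\Sp[\Xi Q]=\E_qQ$ when $\deg Q\le d$. For general $H$, Theorem \ref{Top} gives
\begin{equation}\label{Density}
|\E_qH-\E_\Sp[\Xi H]|\le C_0^gq^{-c_0g}\|H\|_{\dim}.
\end{equation}

\begin{lem}\label{Dimension}
We have $\|W\|_{\dim}\le e^{CN}$. If $k$ has compact support, then $\|\ell_1[k]\|_{\dim}\le e^{CN}$.
\end{lem}

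\begin{proof}
Newton's identity writes $p_m$ as $\sum_{j=1}^m(-1)^{j-1}j\,e_jh_{m-j}$. Here $e_j$ and $h_j$ are the characters of the exterior and symmetric powers of $\mathbb C^N$. Hence, for $0<x\le\frac12$,
\[
\|p_m\|_{\dim}\le m\,x^{-m}\Big(\frac{1+x}{1-x}\Big)^N\le m\,x^{-m}e^{4xN}.
\]
Taking $x=\frac12$ proves the second claim. Taking $x=1/B$ gives $\|\mathsf D_B\|_{\dim}\le\exp(CN\log B/B)$. There are $O(\log N)$ nonzero $\mathsf D_B$, so
\[
\|W\|_{\dim}\le N^C\exp\Big(CN\sum_BK_B\frac{\log B}B\Big)\le e^{CN}.\qedhere
\]
\end{proof}

\begin{lem}\label{XiShift}
If $t$ is complex and $|t_m|\le\rho$ for $m\le d$, then $\tE_\Sp[\Xi(p-t)]=1+O_\rho(q^{-1/2})$ for $q\ge q_0(\rho)$.
\end{lem}

\begin{proof}
We may assume that $t_m=0$ for $m>d$. Give $t_m$ degree $m$, and let $Q_t$ be the part of $\mathsf e_t/\cG(t)$ of degree at most $d$ in $t$. As a polynomial in $p$, it has degree at most $d$. Replacing $t_m$ by $2^{-m}t_m$ in the expansion shows that $|Q_t|_1\ll_\rho2^d$.

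By (\ref{Shift}), $\tE_\Sp[\Xi(p-t)]=\tE_\Sp[\Xi\,\mathsf e_t]/\cG(t)$. The left side has degree at most $d$ in $t$. Lemmas \ref{Twisted} and \ref{Short} therefore give
\[
\tE_\Sp[\Xi(p-t)]=\tE_\Sp[\Xi Q_t]=\E_\Sp[\Xi Q_t]=\E_qQ_t=\tE_qQ_t+O_\rho(q^{-1/2}).
\]
Put $t(x)=(x^mt_m)_m$. Then $\tE_qQ_t$ is the sum of the Taylor coefficients, up to order $d$, of $x\mapsto\tE_q\mathsf e_{t(x)}/\cG(t(x))$. By Lemma \ref{Euler}(b), this function is $1+O_\rho(q^{-1/2})$ on $|x|\le2$. Cauchy's estimates finish the proof.
\end{proof}

\subsection{Weighted ratios and local statistics}

\begin{prop}\label{Ratios}
Let $\Pi$ be as in (\ref{PiDef}), and let $T=2+\max_j(|\alpha_j|+|\gamma_j|)$. Then
\[
\E_\Sp[W\Pi]\ll T^C\cN,\qquad\E_\U[W\Pi]\ll T^CN^{s^2},\qquad\E_\Sp[(\Xi-1)W\Pi]\ll q^{-1/2}T^C\cN .
\]
Moreover, for fixed $\alpha_j,\gamma_j$, uniformly for $\theta$ in compact subsets of $(0,\pi)$,
\begin{equation}\label{Bulk}
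(2\sin\theta)^{s^2+s}\E_\Sp[W\Pi]=\E_\U[W\Pi]+o(N^{s^2})\qquad\text{as }g\to\infty.
\end{equation}
\end{prop}

\begin{proof}
Since $\deg(\Xi W)\le g$, Lemma \ref{Twisted} applies. Insert (\ref{Mixture}), put $t_m=u_m\cos m\theta$, and use (\ref{Shift}). With $J_\epsilon=b_\epsilon\,\cG(t)\exp(\sum_mt_m\tau_m/m)$, we obtain
\begin{equation}\label{Swap}
\E_\Sp[W\Pi]=\sum_\epsilon\int J_\epsilon\,d\mu,\qquad
\E_\Sp[\Xi W\Pi]=\sum_\epsilon\int J_\epsilon\,\tE_\Sp[\Xi(p-t-\tau)]\,d\mu .
\end{equation}
The sequence $t$ is supported in $m\le N$, and both $t_m$ and $\tau_m$ are bounded there. In view of Lemma \ref{XiShift} and (\ref{MixtureBounds}), the two symplectic bounds follow from the estimate
\begin{equation}\label{JBound}
|J_\epsilon|\ll e^{Cn}\,T^C\,(\omega/N)^{\kappa^2}\,\cN ,
\end{equation}
which we now prove.

The prefactor of $b_\epsilon$ has modulus at most $1$. Every other factor has the form $1-e^{\ii(\sigma+\sigma')\theta-z/N}$, where $\sigma,\sigma'$ are the two sides, $|z|\ll T$ and $|\Re z|\ll1$. For the factors in the denominator, $|\Re z|\ge1$. A factor pairing opposite sides is therefore $\ll T/N$, and is $\gg1/N$ if it lies in the denominator. A factor pairing equal sides is $\ll T/\omega$, and is $\gg1/(T\omega)$ if it lies in the denominator.

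Let $a_\pm$ and $a'_\pm$ be the numbers of $x'_j$ and of $y_j$ on side $\pm$. Then $a_\pm-a_\pm'=\pm\kappa$. The resulting exponent of $N$ is $(a_+-a'_+)(a_--a'_-)=-\kappa^2$. The exponent of $\omega$ is
\[
\sum_\pm\Big(\tfrac12a_\pm(a_\pm+1)+\tfrac12a'_\pm(a'_\pm-1)-a_\pm a'_\pm\Big)=\kappa^2 .
\]
Hence $b_\epsilon\ll T^C(\omega/N)^{\kappa^2}$.

By (\ref{MixtureBounds}) and (\ref{Size}), $|\cG(t)|\ll e^{Cn}\cN$. For $m\le N$ we have
\begin{equation}\label{Tau}
e^{\mp\ii m\theta}\tau^\pm_m=\pm\kappa+O(\min(1,Tm/N)).
\end{equation}
The main term of $\tau_m$ is thus $2\ii\kappa\sin m\theta$, which is purely imaginary, while $t^0$ is real. It follows that $\Re\sum_mt_m\tau_m/m\ll n+\log T$. This proves (\ref{JBound}).

In the unitary case, Lemma \ref{Twisted} gives $\E_\U[W\Pi]=\sum_{\kappa=0}\int J^\U_\epsilon d\mu$, where
\[
J^\U_\epsilon=b^\U_\epsilon\exp\sum_m\frac1m\Big(\frac{u_m^2}4+\frac{u_m}2\big(e^{\ii m\theta}\tau_m^-+e^{-\ii m\theta}\tau_m^+\big)\Big).
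\]
The same count gives $b^\U_\epsilon\ll T^C$. By (\ref{Tau}), $J^\U_\epsilon\ll e^{Cn}T^CN^{s^2}$, which proves the unitary bound.

It remains to prove (\ref{Bulk}). Here $\omega\ll1$, so the terms with $\kappa\ne0$ are negligible by (\ref{JBound}). Suppose that $\kappa=0$. On each side, the numerator and denominator of $b_\epsilon$ then contain equally many factors pairing that side with itself, and each is $1-e^{\pm2\ii\theta}+o(1)$. So $b_\epsilon=b_\epsilon^\U(1+o(1))$. The exponents in $J_\epsilon$ and $J_\epsilon^\U$ differ by
\[
\sum_m\frac1m\Big(\Big(\frac{u_m^2}4+\frac{u_{2m}}2\Big)\cos2m\theta+\frac{u_m}2\big(e^{\ii m\theta}\tau^+_m+e^{-\ii m\theta}\tau^-_m\big)\Big).
\]
Fix $(\xi_B)$ with $n<\infty$; this holds $|\mu|$-almost everywhere. Then $u_m$ is a fixed smooth compactly supported function of $m/N$, with value $2s$ at $0$. Also, $e^{\mp\ii m\theta}\tau^\pm_m$ is a fixed smooth function of $m/N$ which vanishes at $0$. By partial summation, the last display equals
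\[
(s^2+s)\sum_m\frac{\cos2m\theta}m+o(1)=-(s^2+s)\log(2\sin\theta)+o(1).
\]
Dominated convergence gives (\ref{Bulk}).
\end{proof}

\begin{prop}\label{Moments}
Let $H$ be a product, possibly empty, of finitely many factors $\ell_1[k]$ or $\overline{\ell_1[k]}$, where each $k$ is smooth and compactly supported in $[0,\infty)$. Then $\E_\Sp[WH]\ll\cN$ and, for $q$ and $g$ large,
\[
\E_q[WH]=\E_\Sp[WH]+O(q^{-1/2}\cN).
\]
Formula (\ref{Bulk}) holds with $H$ in place of $\Pi$. Finally, for each such $k$ there is $c>0$ with $\E_\Sp[We^{c|\ell_1[k]|}]\ll\cN$.
\end{prop}

\begin{proof}
For $\Re z>0$ we have $(f'/f)(z)=N^{-1}\sum_mp_me^{\ii m\theta}e^{-mz/N}$. Extend $k(u)e^{2u}$ to a function in $C_c^\infty(\mathbb R)$ and apply Fourier inversion. This gives a Schwartz function $h$, independent of $N$, such that
\begin{equation}\label{Fourier}
\ell_1[k]=\int_{\mathbb R}h(v)\,\frac{f'}f(2+\ii v)\,dv .
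\end{equation}
Next, $f(z)$ is a linear combination of the functions $e^{-uz}$ with $0\le u\le1$. So, for each $j$ and for $1\le\Re z\le3$, both $f(z)$ and $f'(z)$ can be written as $\int h_1(v)f(j+\ii\Im z+\ii v)\,dv$. Here $h_1$ ranges over a bounded set of Schwartz functions, independent of $N$.

Using the line $\Re\alpha=j$ for the $j$-th factor, we see that $H$ is an integral of products $\Pi$ as in (\ref{PiDef}). The weight in this integral decays faster than any power of $T$. So all the conclusions of Proposition \ref{Ratios} hold for $H$, without the factors $T^C$. By Lemma \ref{Dimension}, $\|WH\|_{\dim}\le e^{CN}$. Hence (\ref{Density}) gives $\E_q[WH]=\E_\Sp[\Xi WH]+O(q^{-1/2})$. This proves all but the last claim.

The same interpolation shows that $\E_\Sp[W|f(z)/f(z')|^2]\ll(1+|z|+|z'|)^C\cN$ for $1\le\Re z,\Re z'\le3$. For $\Re z=2$,
\[
\frac{f'}f(z)=\frac1\pi\int_0^{2\pi}\log\Big|\frac{f(z+e^{\ii a})}{f(z)}\Big|\,e^{-\ii a}\,da .
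\]
Insert this in (\ref{Fourier}) and apply Jensen's inequality. For small $c$, the quantity $e^{c|\ell_1[k]|}$ is then at most an average of $|f(z)/f(z')|^2+|f(z')/f(z)|^2$, against a rapidly decaying probability measure. The last claim follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{Compare}]
It suffices to prove (\ref{CompareA}) along any sequence $(q,g,\theta)$ with $q\to\infty$. We may assume that $g$ is constant or that $g\to\infty$.

If $g$ is constant, the law of $\Theta_D$ converges weakly to Haar measure \cite[Chapter 10]{KatzSarnak}. The functions $\Theta\mapsto\Phi(f)$, for $\theta\in[0,\pi]$, form a compact family of continuous class functions. So the claim holds.

Suppose that $g\to\infty$. Fix $A$, and let $\nu$ and $\nu'$ be the finite measures $\cN^{-1}\E_\Sp[W\,\cdot\,]$ and $\cN^{-1}\E_q[W\,\cdot\,]$. By Proposition \ref{Moments}, their masses are bounded. So are the second moments of $\mathsf V_1$ and $\mathsf V_A$, since both have the form $\ell_1[k]$ with $k$ compactly supported. By Lemma \ref{Pointwise} and Montel's theorem, the laws of $F_A$ under $\nu$ and $\nu'$ are tight in $\mathcal B_R$. We claim that, along any subsequence on which both converge, the limits coincide.

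First consider finitely many compactly supported $k_1,\dots,k_l$. The vector $(\ell_1[k_j])_j$ has bounded moments of all orders under $\nu$ and $\nu'$, and the differences of these moments tend to $0$. Under $\nu$ it has a bounded exponential moment. Its subsequential limit laws are therefore determined by their moments, and are the same for $\nu$ and $\nu'$.

Now let $z\in[1,2]$. Then
\[
F_A(z)=\exp\ell_1[k_z],\qquad k_z(u)=\frac{\varphi(Au)-e^{-zu}}u .
\]
For any $\varepsilon>0$, we can write $k_z$ as a compactly supported function plus a function $k$ with $k(0)=0$ and $\|k\|_*\le\varepsilon$. By (\ref{Poisson}) and Lemma \ref{Pointwise}, $|\ell_1[k]|\le\varepsilon(1+2|\mathsf V_1|)$. This is uniformly small in $L^2(\nu)$ and in $L^2(\nu')$. Hence the two limit laws of $F_A$ have the same finite-dimensional marginals at points of $[1,2]$. Evaluation at the rational points of $[1,2]$ is a continuous injection on the Polish space $\mathcal B_R$, so these marginals determine a finite Borel measure. This proves the claim.

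Since $\Phi_A$ is bounded and continuous, it follows that
\[
\E_q[W\Phi_A(F_A)]-\E_\Sp[W\Phi_A(F_A)]=o(\cN).
\]
By (\ref{Reduce}), $\limsup|\E_q\Phi(f)-\E_\Sp\Phi(f)|/\cN\ll1/A$, with a constant independent of $A$. Letting $A\to\infty$ proves (\ref{CompareA}).

For (\ref{CompareB}), apply the same argument to the measures $N^{-s^2}(2\sin\theta)^{s^2+s}\E_\Sp[W\,\cdot\,]$ and $N^{-s^2}\E_\U[W\,\cdot\,]$. Their moments match by Proposition \ref{Moments}, and Proposition \ref{Reduction} applies to both averages.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{SecMain}

Take $R=4$. If $F\in\mathcal B_4$ has $n$ zeros in $|z|\le2$, dividing by a Blaschke product gives
\begin{equation}\label{Blaschke}
\sup_{|z|\le2}|F(z)|\le(4/5)^n\|F\| .
\end{equation}
The integrand in (\ref{Joint}) is singular when $h<0$ or $h>s$. The next lemma supplies the necessary uniform integrability.

\begin{lem}\label{UI}
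For $q\ge11$ and $-1<p<2s+1$,
\[
\E_q\int_I|Z_D|^{2s}\Big|\frac{Z_D'}{NZ_D}\Big|^pd\theta\ll_{p,I}N^{s^2}.
\]
\end{lem}

\begin{proof}
Cover $I$ by $O(N)$ intervals of length $2/N$ centred at points $\theta\in I$. For such a $\theta$, put
\[
Y(v)=\frac{Z'_D}{NZ_D}\Big(\theta-\frac vN\Big)=-\ii\Big(\frac{f'}f(\ii v)+\frac12\Big).
\]
It suffices to show that $\E_q\int_{-1}^1|f(\ii v)|^{2s}|Y(v)|^pdv\ll N^{s^2}$. Let $n$ be the number of zeros of $f$ in $|z|\le2$.

Suppose that $p\ge0$. Put $F=f/\|f\|$, and let $\Delta(v)$ be the minimum of $1$ and the distance from $\ii v$ to the zeros of $F$. Then $|F(\ii v)|\ll\Delta(v)$. The Borel--Carath\'eodory inequality gives
\[
|(F'/F)(\ii v)|\le2\Delta(v)^{-1}\log(1/|F(\ii v)|).
\]
Choose $0<\delta<s$ with $2s-2\delta-p>-1$. By (\ref{Blaschke}),
\[
\int_{-1}^1|F|^{2s}|F'/F|^pdv\ll(4/5)^{\delta n}\int_{-1}^1\Delta(v)^{2s-2\delta-p}dv\ll(4/5)^{\delta n}(n+1)\ll1 .
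\]
The required bound now follows from the first estimate in (\ref{Tail}).

Suppose that $p<0$. Since $Z_D$ has only real zeros, $Y'(v)=\sum_x(v-x)^{-2}$, where $\ii x$ runs over the zeros of $f$. This is at least $\sC_1/2$ for $|v|\le1$. Integrating between consecutive zeros gives $\int_{-1}^1|Y|^pdv\ll(n+1)\sC_1^p$. By (\ref{Blaschke}), it is therefore enough to bound $\E_q[\|f\|^{2s}\sC_1^p]$.

On $\Omega_A$, Lemma \ref{Pointwise} gives $A/4\le\sC_A\le A^2\sC_1$. Hence (\ref{Tail}) yields
\[
\E_q\big[\|f\|^{2s};\ \sC_1<1/(4A)\big]\ll e^{-A}N^{s^2}.
\]
Summing over dyadic $A$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For (\ref{Central}), apply (\ref{CompareA}) with $\theta=0$, $2s=k$ and $\Phi(F)=|F(0)|^k$. Then $\cN=N^{k(k+1)/2}$. By \cite{KS2}, $\E_\Sp\det(1-\Theta)^k$ is asymptotic to the right side of (\ref{Central}).

For (\ref{Joint}), let $\psi$ be bounded and continuous on $\mathbb R$. The functional
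\[
\Phi(F)=|F(0)|^{2s}\,\psi\big(\Im(F'(0)/F(0))\big),
\]
extended by $0$ where $F(0)=0$, is admissible. On $f$ it takes the value $|Z_D(\theta)|^{2s}\psi(Z_D'(\theta)/(NZ_D(\theta)))$. For $\mathrm U(N)$ and $\theta=0$, we have $\Im(f'/f)(0)=\frac1{2N}\sum_j\cot(\theta_j/2)$. By \cite{KS1}, $\E_\U|f(0)|^{2s}\sim N^{s^2}G(1+s)^2/G(1+2s)$. The definition of $\mathsf X_2(s)$ and Theorem \ref{Compare} now give
\[
N^{-s^2}\,\E_q\int_I|Z_D|^{2s}\,\psi\Big(\frac{Z_D'}{NZ_D}\Big)d\theta\longrightarrow c_I(s)\frac{G(1+s)^2}{G(1+2s)}\,\mathbb E\,\psi\big(\mathsf X_2(s)/2\big).
\]
This is weak convergence of finite measures on $\mathbb R$. By Lemma \ref{UI}, these measures have bounded absolute moments of every order $p\in(-1,2s+1)$. By Fatou's lemma, the limit has these moments too. In particular $\mathsf X_2(s)\ne0$ almost surely. Since the range of $p$ is open, $|x|^{2h}$ is uniformly integrable. This proves (\ref{Joint}), with a finite and positive constant.

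For (\ref{Discrete}), let $\psi\ge0$ be continuous and supported in $|z|\le1$, with $\int\psi(\ii v)\,dv=1$. Put
\[
\Phi(F)=\sum_{F(z)=0}\psi(z)|F'(z)|^{2s}.
\]
This is continuous at every $F\ne0$, by Hurwitz's theorem. By (\ref{Blaschke}) it is $\ll n(4/5)^{2sn}\|F\|^{2s}\ll\|F\|^{2s}$. So $\Phi$ is admissible.

Each zero $\theta'$ of $Z_D$ contributes $N^{-2s}|Z_D'(\theta')|^{2s}\psi(\ii N(\theta-\theta'))$ to $\Phi(f)$. The sum in (\ref{Discrete}) therefore lies between the two values of $N^{2s+1}\int\Phi(f)\,d\theta$ obtained by shrinking and by enlarging $I$ by $1/N$ at each end.

By \cite{HKO}, the mean of $|\frac{d}{dx}\det(1-x\Theta)|^{2s}$ at the zeros, for Haar distributed $\Theta\in\mathrm U(N)$, is asymptotic to $N^{s(s+2)}G(2+s)^2/G(3+2s)$. Averaging over $\theta\in[0,2\pi)$, we obtain
\[
\E_\U\Phi(f)\sim\frac1{2\pi}\frac{G(2+s)^2}{G(3+2s)}N^{s^2}.
\]
Theorem \ref{Compare} now gives (\ref{Discrete}).
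\end{proof}

\end{document}
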